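\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[a4paper,scale={0.74,0.76}]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\p}{\mathrm P}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}

\begin{document}

\title{The disordered pinning model at its critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the pinning model in an i.i.d.\ environment, with return
probabilities $K(n)\sim c_Kn^{-1-\alpha}$, at fixed disorder strength and
exactly at the quenched critical point. Suppose that this point differs from
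the annealed one, as is always the case for $\alpha\ge\frac12$. We prove that
the partition functions are attracted to the self-similar exponential solution
of the Derrida--Retaux equation. Two results on the trajectories follow:
\begin{itemize}
\item The critical polymer has only finitely many contacts. This happens if and
only if the quenched and annealed critical points differ.
\item The averaged probability of a contact beyond $n$ is asymptotic to
$\frac{2\pi\theta}{\sin(\pi\theta)}\frac1{\log n}$, where
$\theta=\frac1{1+\alpha}$, whatever the law and the strength of the disorder.
\end{itemize}
The proofs use no hierarchical approximation and no knowledge of the value of
the critical point.
\end{abstract}

\maketitle

\section{Introduction}

A disordered pinning model is a renewal process which collects a random reward
or penalty at every point it visits. As the mean reward increases, it passes
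from a delocalized to a localized phase. It is a standard setting in which to
ask how disorder changes a phase transition; see \cite{G07,G11}.

Caravenna, Sun and Zygouras \cite{CSZ} showed that relevant disorder survives
in a scaling limit where its strength vanishes as the system grows. Their
continuum model describes how the system moves away from the homogeneous
critical point. In this paper we determine where it goes. We keep the disorder
strength fixed and look at the quenched critical point on arbitrarily large
scales. We find:
\begin{itemize}
\item an explicit \emph{universal limit} for the partition functions,
cf.\ Theorem~\ref{T:fixed};
\item a \emph{characterization of disorder relevance} by the critical
trajectories, cf.\ Theorem~\ref{T:finite};
\item an \emph{exact tail} for the last contact, cf.\ Theorem~\ref{T:last}.
\end{itemize}

We write $x_n\sim y_n$ if $x_n/y_n\to1$, and $\la\mu,f\ra:=\int f\,\dd\mu$.
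Intervals of sites are intervals of integers. The positive constants $c,C$ may
change from line to line and may depend on the model. Subscripts such as $C_B$
record further dependence.

\subsection{Disordered pinning models}

Let $\tau=\{0=\tau_0<\tau_1<\cdots\}$ be a non-terminating renewal process with
law $\p$. We assume that, for some $\alpha>0$ and $c_K>0$,
\begin{equation}\label{e:K}
K(n):=\p(\tau_1=n)>0\quad\forall n\ge1,\qquad K(n)\sim c_K\,n^{-1/\theta},
\qquad\text{where }\theta:=\frac1{1+\alpha}.
\end{equation}
We set $\overline K(n):=\p(\tau_1>n)$. The disorder
$(\omega_n)_{n\in\mathbb Z}$ is i.i.d.\ under $\PP$, with mean zero, variance
one and $\Lambda(t):=\log\E e^{t\omega_1}<\infty$ for all $t$. For $\beta>0$
and $h\in\R$ let $z_n:=e^{\beta\omega_n-\Lambda(\beta)+h}$.

The pinning model $\p_N^\omega$ is the law of $\tau\cap[0,N]$ obtained by
reweighting $\p$ by $\prod_{n\in\tau\cap(0,N]}z_n$. Its conditioned version is
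$\p_N^{\omega,\rm c}:=\p_N^\omega(\,\cdot\mid N\in\tau)$. We define
\[
Z(m,n):=\sum_{k\ge0}\ \sum_{m=n_0<\cdots<n_k=n}\ \prod_{i=1}^kK(n_i-n_{i-1})z_{n_i},
\qquad Z_n:=Z(0,n),\qquad S_N:=\sum_{n=0}^NZ_n,
\]
so that $Z_0=1$ and $Z_n\ge Z_m\,Z(m,n)$.

The free energy $F(h):=\lim_n\frac1n\log Z_n$ exists a.s.\ and in $L^1$. It is
non-random, non-negative, non-decreasing and convex \cite[Ch.~4]{G07}. The
\emph{quenched critical point} is $h_c:=\sup\{h:F(h)=0\}\in[0,\infty)$. The
annealed critical point is $0$, because $\E Z_n$ grows exponentially if and
only if $h>0$.

We say that disorder is \emph{relevant} if $h_c>0$. Under \eqref{e:K} it is
known that
\begin{equation}\label{e:shift}
\alpha\ge\tfrac12\quad\Longrightarrow\quad h_c>0\ \text{ for every }\beta>0;
\end{equation}
see \cite{AZ09,DGLT,GLT}, and \cite{BL} for the general statement. For
$\alpha<\frac12$ one has $h_c=0$ when $\beta$ is small (see e.g.\ \cite{L10}),
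and $h_c>0$ when $\beta$ is large if $\omega_1$ is unbounded above \cite{T08}.

\subsection{The Derrida--Retaux scenario}

When disorder is relevant there is no formula for $h_c$, and the nature of the
critical point has long been debated. Tang and Chat\'e \cite{TC} argued that it
is governed by rare favorable regions and is of Kosterlitz--Thouless type. A
different prediction is made in \cite{Mon}, and \cite{DR} reviews the debate.

Derrida and Retaux \cite{DR} simplified the hierarchical version of the model
to the recursion $X_{n+1}=(X_n+X_n'-1)_+$, studied earlier in \cite{CEGM}. From
it they formally derived the equation
\begin{equation}\label{e:DR}
\partial_tf(x,t)=\partial_xf(x,t)+\int_0^xf(y,t)f(x-y,t)\,\dd y,\qquad x>0,
\end{equation}
and they associated the critical point with the solution
\begin{equation}\label{e:sol}
f(x,t)=\frac2{t^2}\,e^{-2x/t}.
\end{equation}
The recursion and its continuous versions have since been studied in depth
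\cite{CDDHLS,CDDS,HMP}. These works rely on an exact recursion and an explicit
criticality condition. The pinning model has neither.

\subsection{Main results}

To a non-empty set $A=\{n_1<\cdots<n_k\}$ we give the weight
\[
w(A):=c_K\prod_{i=1}^kz_{n_i}\prod_{i=2}^kK(n_i-n_{i-1}).
\]
Our basic object is a power of the partition function with two free ends: for
an interval $I$,
\begin{equation}\label{e:W}
W(I):=\frac1{|I|}\bigg(\sum_{\emptyset\ne A\subseteq I}w(A)\bigg)^{\theta},
\qquad W_N:=W((0,N]).
\end{equation}

\begin{theorem}[Convergence to the Derrida--Retaux fixed point]\label{T:fixed}
Assume $h=h_c>0$. For every bounded continuous $g:\R\to\R$,
\begin{equation}\label{e:fixed}
\lim_{N\to\infty}\ (\log N)\;\E\bigg[W_N\,g\Big(\frac{\log W_N}{\log N}\Big)\bigg]
=\int_0^\infty g(x)\,2e^{-2x}\,\dd x .
\end{equation}
In particular $\E W_N\sim1/\log N$.
\end{theorem}

Thus the measure $\E[W_N;\log W_N\in\dd x]$ is asymptotically \eqref{e:sol} at
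time $t=\log N$, with no adjustable constant.

Here is why \eqref{e:DR} appears. Cut $(0,BN]$ into $B$ blocks $I_i$ of length
$N$. Sets inside one block contribute $W(I_i)/B$ to $W_{BN}$. Sets meeting two
blocks at distance $r$ contribute about $W(I_i)W(I_{i+r})/(Br)$. Suppose that
large values are so rare that these contributions do not compete. Then the
measure above is shifted by $-\log B$, and it gains $\sum_{r<B}1/r\approx\log B$
times its convolution square. The work lies in proving that the critical system
reaches this dilute regime, stays in it, and selects the solution \eqref{e:sol}.

\smallskip
We turn to the trajectories. If $S_\infty:=\sum_{n\ge0}Z_n$ is finite, we can
define a law on finite sets by
\[
\p_\infty^\omega\big(\tau=\{0=n_0<\cdots<n_k\}\big)
:=\frac1{S_\infty}\prod_{i=1}^kK(n_i-n_{i-1})z_{n_i}.
\]

\begin{theorem}[Disorder relevance and critical trajectories]\label{T:finite}
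Let $h=h_c$.
\begin{enumerate}
\item[(i)] If $h_c>0$, then $S_\infty<\infty$ a.s. The total variation distance
between $\p_N^\omega$ and $\p_\infty^\omega$ tends to $0$ in
$\PP$-probability. So does the distance between $\p_N^{\omega,\rm c}$ and the
law of $\tau\cup(N-\bar\tau)$, where $(\tau,\bar\tau)$ has law
$\p_\infty^\omega\otimes\p_\infty^{\bar\omega}$ and
$\bar\omega_n:=\omega_{N-n}$. In particular, the number of contacts is tight
under both averaged laws.
\item[(ii)] If $h_c=0$, then $S_\infty=\infty$ a.s., and
$\E\,\p_N^\omega(|\tau|\le m)\to0$ for every $m$.
\end{enumerate}
\end{theorem}

In case (i) the contact set is finite, but its extent has a very heavy tail.

\begin{theorem}[Universal law of the last contact]\label{T:last}
If $h=h_c>0$, then as $n\to\infty$
\begin{equation}\label{e:last}
\E\,\p_\infty^\omega(\max\tau>n)\sim\frac{2\kappa}{\log n},
\qquad\text{where }\ \kappa:=\frac{\pi\theta}{\sin(\pi\theta)}.
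\end{equation}
\end{theorem}

\subsection{Discussion and perspectives}

We compare these results with earlier work and indicate what they leave open.

\step{1. (Disorder relevance).}
For $h<h_c$, Mourrat \cite{Mou} proved that $S_\infty<\infty$, and Alexander
and Zygouras \cite{AZ14} proved that the number of contacts is tight. At
$h=h_c$, the best published bound that we know of is $N^{1/2+\eps}$ contacts.
Lacoin \cite{L10} deduced it from the smoothing inequality of Giacomin and
Toninelli \cite{GT}. Theorem~\ref{T:finite} replaces it by $O(1)$ when disorder
is relevant. The contrast with \cite{CSZ} is sharp. There the limit of $\tau/N$
has Hausdorff dimension $\alpha$, while here it is $\{0,1\}$ under the
conditioned law.

\step{2. (Universality).}
The limits in \eqref{e:fixed} and \eqref{e:last} depend neither on $\beta$ nor
on the law of $\omega_1$. For the returns of the simple random walk, the
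constant in \eqref{e:last} is $8\pi/(3\sqrt3)$ for every $\beta>0$. The same
fixed point governs the case $\alpha>1$, where the homogeneous transition is of
first order, and the case $\alpha<\frac12$ at strong disorder.

\step{3. (Ideas taken from elsewhere).}
We use the rare stretch strategy of \cite{BG,GT} and the fractional moment
criterion of \cite{DGLT}. The exponent $1/(1+\alpha)$ appears in the bounds of
\cite{T08}. We show that it is exactly the moment threshold at $h_c$, which is
analogous to the threshold $1+2/d$ for directed polymers \cite{JL}. Our
concatenation arguments imitate the proof of the Kraft--McMillan inequality.
Identity \eqref{e:d} at frequency zero is the continuous form of an identity in
\cite{CEGM,CDDHLS}. Its use at all frequencies is suggested by inverse spectral
theory, where \eqref{e:DR} is Simon's $A$-equation \cite{S}.

\step{4. (Further questions).}
We do not treat $h>h_c$. We also exclude slowly varying corrections in
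\eqref{e:K}. Formally, a power of $\log n$ there adds a multiple of $f/t$ to
\eqref{e:DR}, so we expect it to change the limit. It would be interesting to
prove a local version of \eqref{e:last}, and to show that a distant cluster of
contacts is described by the critical tree of \cite{HMP,CDDS}.

\subsection{Organization of the paper}
\begin{itemize}
\item In Section~\ref{S:Z} we prove a priori estimates, which show that the
critical system is dilute on some large scales.
\item In Section~\ref{S:conv} we derive \eqref{e:DR} and prove
Theorem~\ref{T:fixed}.
\item In Section~\ref{S:paths} we prove Theorems~\ref{T:finite}
and~\ref{T:last}.
\item In Appendix~\ref{A:DR} we prove a decay estimate and a uniqueness theorem
for \eqref{e:DR}. It can be read independently.
\end{itemize}

\section{Critical partition functions}\label{S:Z}

In this section we set up the block decomposition and prove the estimates in
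which criticality and relevance are used (Theorem~\ref{T:apriori}).

\subsection{Fine properties of block partition functions}

A set can pass from one block to the next by a very short jump. To control this
we give extra weight to sets that come close to the ends of a block. For
$\emptyset\ne A\subseteq I=(m,n]$ let $d_-:=\min A-m$ and $d_+:=n+1-\max A$.
Define
\[
W^*(I):=\bigg(\sum_{\emptyset\ne A\subseteq I}
\frac{w(A)}{(d_-d_+)^{1/(2\theta)}}\bigg)^{\theta}\ \ge\ W(I),
\]
and put $W_N^*:=W^*((0,N])$, $a(N):=\E W_N$ and $a^*(N):=\E W_N^*$.

Let $x\oplus y:=(x^{1/\theta}+y^{1/\theta})^\theta$, so that
$\max(x,y)\le x\oplus y\le x+y$. We call $g:[0,\infty)\to[0,\infty)$
\emph{admissible} if $g(0)=0$, $g$ is non-decreasing and $g(x)/x^{1/\theta}$ is
non-increasing. Such a function satisfies $g(x\oplus y)\le g(x)+g(y)$, and
$g(\lambda x)\le\lambda^{1/\theta}g(x)$ for $\lambda\ge1$.

Partition $I$ into consecutive blocks $I_1,\dots,I_B$. For
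$\emptyset\ne J\subseteq\{1,\dots,B\}$, define $V_J$ and $V_J^*$ like $W(I)$
and $W^*(I)$, keeping only the sets that meet exactly the blocks indexed by
$J$. If $A$ and $A'$ lie in two different blocks, with $A$ on the left, then
$w(A\cup A')=w(A)w(A')K(\min A'-\max A)/c_K$. The gap between them is at least
$\max(d_+,d_-')$, each distance being measured in its own block. Hence
\begin{equation}\label{e:gap}
K(\min A'-\max A)\le C\,(d_+d_-')^{-1/(2\theta)}.
\end{equation}
It follows that
\begin{equation}\label{e:dec}
W(I)=\bigoplus_JV_J,\qquad W^*(I)=\bigoplus_JV_J^*,\qquad
V_J\le V_J^*\le C^{|J|-1}\prod_{i\in J}W^*(I_i).
\end{equation}
For equal blocks we have $V_{\{i\}}=W(I_i)/B$, so
\begin{equation}\label{e:a}
a(BN)\le a(N)+C_B\,a^*(N)^2\qquad\text{if }a^*(N)\le1 .
\end{equation}
From now on $b:=128$. The next two lemmas hold for every $h$, with constants
that depend only on $K$.

\begin{lemma}[Upper recursion]\label{L:rec}
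There are $C_0\ge1$ and $\eps_0\in(0,1)$ such that the following holds. For
admissible $g$,
\begin{align}
\E g(W_{bN})&\le b\,\E g(W_N/b)+R_N(g),\label{e:rec}\\
\E g(W^*_{bN})&\le b\,\E g(W_N)+2\,\E g(W_N^*/8)+R_N(g),\label{e:rec*}
\end{align}
where $R_N(g):=\sum_{|J|\ge2}\E g\big(C_0\prod_{i\in J}W^*(I_i)\big)$ and
$I_1,\dots,I_b$ are disjoint blocks of length $N$. Moreover, for $M\ge b$, with
maxima taken over $N\in\{\lfloor M/b\rfloor,\lceil M/b\rceil\}$,
\begin{equation}\label{e:a*}
a^*(M)\le b\max a(N)+\tfrac12\max a^*(N)\qquad\text{if }\max a^*(N)\le\eps_0 .
\end{equation}
\end{lemma}

\begin{proof}
Let $I$ consist of $b$ blocks with lengths in $[N,2N]$. For a set inside an
interior block $I_i$, the distances in $I$ satisfy $d_-d_+\ge4N^2\ge|I_i|^2$.
So $V^*_{\{i\}}\le W(I_i)$. For a set inside the first or last block, one of
the two distances is at least $64$ times larger in $I$ than in the block. So
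$V^*_{\{i\}}\le W^*(I_i)/8$ for $i\in\{1,b\}$. Now apply $g$ to \eqref{e:dec}.
For \eqref{e:a*} take $g(x)=x$; the terms with $|J|\ge2$ then contribute at
most $C\max a^*(N)^2$.
\end{proof}

\begin{lemma}[Finite size criterion]\label{L:crit}
There is $c_0>0$ with the following property. If $s\in(0,\alpha)$ and
$\E(W_N^*)^{1+s}\le c_0s$ for some $N$, then $\E Z_n^{\theta(1+s)}\le1$ for all
$n$. In particular $F(h)=0$.
\end{lemma}

\begin{proof}
Let $u_k$ and $u_k^*$ be the moments of order $1+s$ of $W_{b^kN}$ and
$W^*_{b^kN}$. By Lemma~\ref{L:rec}, as long as $u_k^*\le1$,
\[
u_{k+1}\le b^{-s}u_k+C(u_k^*)^2,\qquad
u^*_{k+1}\le b\,u_k+\tfrac14u_k^*+C(u_k^*)^2 .
\]
For small $c_0$ the region $\{u\le c_0s,\ u^*\le2bc_0s\}$ is invariant, so
$u_k$ is bounded. Since $c_Kz_1Z(1,n+1)\le(MW_M)^{1/\theta}$ for $M>n$, the
sequence $\E Z_n^{\theta(1+s)}$ grows at most polynomially. It is
supermultiplicative, so it never exceeds $1$. Jensen's inequality then gives
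$F(h)=0$.
\end{proof}

\begin{theorem}[A priori estimates]\label{T:apriori}
Assume $h=h_c>0$.
\begin{enumerate}
\item[(i)] \emph{(Moment threshold)} $\E Z_n^\theta\le1$ for all $n$. For every
$\gamma\in(\theta,1)$ there is $n$ with $\E Z_n^\gamma>1$.
\item[(ii)] \emph{(Integrability)} $M_0:=\sup_N\E[W_N\log(e+W_N)]<\infty$.
\item[(iii)] \emph{(Slow growth)} $\E S_N^\theta=N^{o(1)}$ as $N\to\infty$.
\item[(iv)] \emph{(Dilute scales)} For every $\eps>0$ there are arbitrarily
large $N$ such that $a^*(M)\le\eps$ for all $M\in[N,bN]$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{T:apriori}}

The main tool is a short stretch of environment which is very favorable, and so
rare that it can be recognized inside a long sequence. We call it a marker. The
proof has six steps.

\step{Step 1. Markers.}
Suppose that $\gamma\in(0,1)$ and $\E Z_\ell^\gamma>1$. We claim that there is
$c>0$ such that, for all large $n$, there are $L=O(\log n)$ and an event
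$D\in\sigma(\omega_1,\dots,\omega_L)$ with
\begin{equation}\label{e:marker}
n^{-1-o(1)}\le\PP(D)\le n^{-1},\qquad Z_L^\gamma\ge n^{1+c}\ \text{ on }D .
\end{equation}
Let $Q$ be the law of $(\omega_1,\dots,\omega_\ell)$ tilted by $Z_\ell^\gamma$.
Under $Q$ the variable $\gamma\log Z_\ell$ has finite variance; call its mean
$u$. The relative entropy of $Q$ is $H=u-\log\E Z_\ell^\gamma$, and $0<H<u$. Let
\[
D_r:=\bigg\{\Big|\sum_{i=1}^r\gamma\log Z((i-1)\ell,i\ell)-ru\Big|\le r^{2/3}\bigg\}.
\]
Then $Q^{\otimes r}(D_r)\to1$, so $\PP(D_r)=e^{-rH+o(r)}$. On $D_r$ we have
$Z_{r\ell}^\gamma\ge e^{ru-o(r)}$. Choosing $r\sim(\log n)/H$ with
$\PP(D_r)\le1/n$ gives \eqref{e:marker}. We say that $(m,m+L]$ \emph{carries a
marker} if $(\omega_{m+1},\dots,\omega_{m+L})\in D$.

\step{Step 2. The moment of order $\theta$.}
Suppose that $\E Z_\ell^\theta>1$ for some $\ell$, and take $D$ as in
\eqref{e:marker} with $\gamma=\theta$. Cut the half-line into blocks of length
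$L+1$. Let $x_1<x_2<\cdots$ be the first sites of the blocks whose last $L$
sites carry a marker. With $x_0:=-L$,
\[
Z_{x_k+L}\ge\prod_{i=1}^kK(x_i-x_{i-1}-L)\,z_{x_i}\,Z(x_i,x_i+L).
\]
The increments $x_i-x_{i-1}$ are i.i.d.\ with mean $(L+1)/\PP(D)$, and the
$z_{x_i}$ are i.i.d.\ copies of $z_1$. By the law of large numbers and Jensen's
inequality,
\[
\liminf_{k\to\infty}\frac\theta k\log Z_{x_k+L}
\ge(1+c)\log n-\log\frac{L+1}{\PP(D)}-C .
\]
This is positive for large $n$, which contradicts $F(h_c)=0$.

\step{Step 3. Higher moments.}
Let $\gamma_*$ be the largest $\gamma\le1$ such that $\E Z_n^\gamma\le1$ for
all $n$. Step~2 gives $\gamma_*\ge\theta$. Since $h>0$, we have $\gamma_*<1$.
This is the only place where relevance is used. Apply Step~1 with $n=N^q$ and
$\gamma$ slightly larger than $\gamma_*$. For any $q,\eps>0$ and all large $N$,
we get a marker with
\begin{equation}\label{e:marker2}
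L=O(\log N),\qquad\PP(D)\le N^{-q},\qquad\E[Z_L^{\gamma_*};D]\ge N^{-\eps}.
\end{equation}

Let $G_m$ be the event that no subinterval of $(0,m]$ carries a marker. Let
$E_m$ be the event that $G_m$ holds and $(m,m+L]$ carries a marker. As $m$
ranges over the elements of $[0,N]$ in one residue class modulo $L$, the events
$E_m$ are disjoint. Let $\Sigma$ be the sum of $\E[Z_{m+L}^{\gamma_*};E_m]$ over
these $m$. Concatenate $k$ such events, each shifted to start where the
previous one ends. Different sequences $(m_1,\dots,m_k)$ give disjoint events,
so independence and supermultiplicativity yield
\[
\Sigma^k\le\sum_{n=1}^{k(N+L)}\E Z_n^{\gamma_*}\le k(N+L).
\]
Hence $\Sigma\le1$. Summing over residue classes and using \eqref{e:marker2},
we obtain
\begin{equation}\label{e:kraft}
\sum_{m=0}^N\E[Z_m^{\gamma_*};G_m]\le LN^\eps .
\end{equation}

Suppose now that $\gamma_*>\theta$. Choose $\gamma\in(\theta,\gamma_*)$ so
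close to $\gamma_*$ that $\delta:=1-\gamma/\gamma_*$ is smaller than
$\zeta:=\min(\gamma/\theta-1,\frac12)$. Take $q=1+1/\delta$ and
$2\eps<\zeta-\delta$. By H\"older's inequality,
$\E[Z_m^\gamma;G_m^c]\le\PP(G_m^c)^\delta\le1/N$ for $m\le N$. H\"older's
inequality and \eqref{e:kraft} then give
$\sum_{m\le N}\E Z_m^\gamma\le N^{\delta+2\eps}$ for large $N$.

Following \cite{DGLT}, set
\[
\rho_k:=\E[z_1^\gamma]\sum_{m<k}\E Z_m^\gamma\sum_{j\ge k}K(j-m)^\gamma
\ \le\ C\sum_{m<k}(k-m)^{-\zeta}\,\E Z_m^\gamma .
\]
The average of $\rho_k$ over $1\le k\le N$ is $O(N^{\delta+2\eps-\zeta})$. So
$\rho_k<1$ for some $k$, and by continuity this remains true for some $h>h_c$.
Decomposing $Z_n$ at the jump from $[0,k)$ to $[k,n]$ shows that
$\E Z_n^\gamma\le\rho_k\max_{i<n}\E Z_i^\gamma$ for $n\ge k$. Thus
$\E Z_n^\gamma$ is bounded and $F(h)=0$, a contradiction. We conclude that
$\gamma_*=\theta$, which proves (i).

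\step{Step 4. Proof of (ii).}
Let $I_1,I_2,\dots$ be consecutive blocks of length $N$. Let $R$ be a stopping
time for the sequence $(W(I_i))_i$, with values in
$\{1,\dots,r_0\}\cup\{\infty\}$. Restart it $k$ times, obtaining waiting times
$R_1,\dots,R_k$ and values $W^{(1)},\dots,W^{(k)}$ at the selected blocks. A
jump from one selected block to the next is shorter than $2R_iN$. Keeping only
the sets that meet exactly the selected blocks, we get
\[
kr_0\,W_{kr_0N}\ge\prod_{i=1}^k\frac{c\,W^{(i)}}{R_i}
\qquad\text{if all the $R_i$ are finite.}
\]
By (i), $\E W_M\le CM$. We take expectations and $k$-th roots, and let
$k\to\infty$. This gives
\[
\E[W(I_R)/R;\,R<\infty]\le1/c .
\]
By monotone convergence the bound holds for all stopping times.

The choice $R=1$ gives $\E W_N\le1/c$. Next take
$R:=\inf\{i:W(I_i)\ge2i/c\}$. Then $\PP(R<\infty)\le\frac c2\E W_N\le\frac12$,
and therefore
\[
\frac1c\ge\sum_{i\ge1}\frac1{2i}\,\E[W_N;W_N\ge2i/c]
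\ge\frac12\,\E\big[W_N\log_+(cW_N/2)\big].
\]

\step{Step 5. Proof of (iii).}
Take a marker as in \eqref{e:marker2}, with $\gamma_*=\theta$ and $q=1$. Let
$\mathcal N$ be the number of $m\in(0,N]$ such that $(m,m+L]$ carries a marker.
For each such $m$,
\[
\Big(c_Kz_m\,Z(m,m+L)\sum_{n=0}^NZ(m+L,m+L+n)\Big)^\theta\le3N\,W_{3N}.
\]
Summing over these $m$ and using independence, we get
$cN^{-\eps}\,\E S_N^\theta\le\E[\mathcal N\,W_{3N}]$. Within one residue class
modulo $L$, the occurrences of the marker are independent and have probability
at most $1/N$. By convexity, $\E e^{\mathcal N/L}\le e^2$. The inequality
$xy\le e^x+y\log(1+y)$ and part (ii) now give $\E[\mathcal N\,W_{3N}]\le CL$.
Since $\eps$ is arbitrary, (iii) follows.

\step{Step 6. Proof of (iv).}
Fix a small $\eta>0$ and let $s_j:=\E S_{2^j-1}^\theta$. By (iii),
$e^{-\eta j}s_j\to0$. So there are arbitrarily large $n$ such that
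$s_n\le e^{\eta(n-j)}s_j$ for all $j\le n$. For such an $n$ and $0\le j<n$, let
\[
r_j:=2^{-j/\theta}\sum_{A\subseteq[2^j,2^n),\ \min A<2^{j+1}}w(A).
\]
Then $S_{2^n-1}\ge S_{2^j-1}(1+cr_j)$, and the two factors are independent.
Hence $\E(1+cr_j)^\theta\le e^{\eta(n-j)}$. In particular
$\E r_j^\theta\le Ce^{\eta(n-j)}$. Also $\E r_j^\theta\to0$ as $\eta\to0$ when
$n-j$ is fixed, because $r^\theta\le\delta+C_\delta((1+cr)^\theta-1)$ for every
$\delta>0$.

By reflection symmetry, $a^*(m)$ is at most twice the contribution of the sets
with $d_-\le d_+$. For these sets,
$(d_-d_+)^{-1/(2\theta)}\le d_-^{1/2-1/\theta}d_+^{-1/2}$. For a fixed set, the
sum of $d_+^{-1/2}$ over $m<2^n$ is at most $2\cdot2^{n/2}$. By concavity of
$x^\theta$,
\begin{equation}\label{e:avg}
2^{-n}\sum_{m<2^n}a^*(m)\le C\,\E\Big(\sum_{j<n}2^{-(n-j)/2}r_j\Big)^\theta
\le C\sum_{j<n}2^{-\theta(n-j)/2}\,\E r_j^\theta .
\end{equation}
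The right side tends to $0$ as $\eta\to0$, uniformly in the choice of $n$.

Finally, \eqref{e:dec} with two blocks shows that $f(m):=\log(1+Ca^*(m))$ is
subadditive. Thus $f(M)\le\frac2{M-1}\sum_{m<M}f(m)$. By \eqref{e:avg} this is
uniformly small for $2^n/b\le M\le2^n$. \qed

\section{Characterization and universality of the limit}\label{S:conv}

In this section we prove Theorem~\ref{T:fixed}, so $h=h_c>0$ throughout. Given
a starting length $N_0$, we write
\[
N_k:=b^kN_0,\qquad Y_k:=W_{N_k},\qquad Y_k^*:=W^*_{N_k},\qquad
a_k:=\E Y_k,\qquad a_k^*:=\E Y_k^* .
\]
We will often use the admissible function
\[
\chi(x):=\frac{x^{1/\theta}}{1+x^{1/\theta}}\le\min(1,x),
\qquad\text{for which}\quad\int_0^\infty\chi(1/u)\,\dd u=\kappa .
\]

\subsection{Renormalization in the dilute regime}

Blocks with $W$ of order one are those for which the picture in the
introduction is inaccurate. The first lemma shows that they matter little once
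we sum over scales.

\begin{lemma}[Occupation bound]\label{L:occ}
If $a_k^*\le1$ for $k_0\le k\le k_1$, then for every $y>0$
\[
\sum_{k=k_0}^{k_1}\E\chi(Y_k^*/y)\le\frac{C\,\Gamma}y,
\qquad\text{where }\ \Gamma:=a_{k_0}^*+\sum_{k=k_0}^{k_1}(a_k^*)^2 .
\]
\end{lemma}

\begin{proof}
The function $g(x):=y\int_1^\infty\chi(x/(yu))\,\dd u$ is admissible and
$g(x)\le\kappa x$. Moreover
\[
g(x)-b\,g(x/b)=y\int_1^b\chi(x/(yu))\,\dd u\ge c\,y\,\chi(x/y).
\]
Summing \eqref{e:rec} over $k$ therefore gives
$\sum_ky\,\E\chi(Y_k/y)\le C\Gamma$. Let
$O:=\sup_y\sum_ky\,\E\chi(Y_k^*/y)$, which is finite. Summing \eqref{e:rec*}
for the function $y\chi(\cdot/y)$ gives $O\le C\Gamma+O/4$.
\end{proof}

Suppose that $k$ runs over $O(T)$ consecutive values, on which $a_k^*=O(1/T)$,
with $T$ large. Integrating $\PP(Y_k^*>y)\le2\E\chi(Y_k^*/y)$ over
$T^{-2}\le y\le v$, we obtain
\begin{equation}\label{e:occ}
\sum_k\E\min(Y_k^*,v)=O\Big(\frac{\log(Tv)}T\Big)\qquad\text{uniformly in }v\ge1 .
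\end{equation}

\begin{lemma}[One renormalization step]\label{L:step}
Let $B\ge3$ be an integer and $\delta\in(0,1]$. Let $\varphi:\R\to\R$ be
bounded and Lipschitz, with $\varphi=0$ on $(-\infty,\log\delta]$, and put
$g(x):=x\varphi(\log x)$. Let $W=e^X$ and $W'=e^{X'}$ be independent copies of
$W_N$. Write $a^*:=a^*(N)$ and $\nu:=\E\min(W_N^*,1)$. If $a^*\le1$ and $N$ is
large enough, depending only on $B$, then
\begin{equation}\label{e:step}
\E g(W_{BN})=\E\big[W\varphi(X-\log B)\big]
+\sum_{r=1}^{B-1}\frac1r\,\E\big[WW'\varphi(X+X'-\log(Br))\big]+\Delta,
\end{equation}
where
$|\Delta|\le(\|\varphi\|_\infty+\|\varphi'\|_\infty)
\big\{C(a^*)^2+C_{B,\delta}\,(a^*\nu+(a^*)^3)\big\}$
and $C$ does not depend on $B$ or $\delta$.
\end{lemma}

\begin{proof}
We may assume $\|\varphi\|_\infty+\|\varphi'\|_\infty=1$. Then $|g(y)|\le y$
and $|g(x\oplus y)-g(x)|\le y$. We use \eqref{e:dec} with $B$ equal blocks, and
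first show that
\begin{equation}\label{e:add}
\E\Big|g(W_{BN})-\sum_{|J|\le2}g(V_J)\Big|\le C_{B,\delta}\,\big(a^*\nu+(a^*)^3\big).
\end{equation}
Call block $i$ \emph{large} if $W^*(I_i)\ge1$. This has probability at most
$\nu\le a^*$. Discard every $V_J$ with $|J|\ge3$. Discard also every
$V_{\{i,j\}}$, unless $\{i,j\}$ is exactly the set of large blocks. The error
is at most twice the sum of the discarded terms. A pair containing a block that
is not large costs $O(a^*\nu)$ in mean. All other discarded terms cost
$O_B((a^*)^3)$.

Let $U:=\bigoplus_iW(I_i)/B$. At most one pair $V=V_{\{i,j\}}$ remains. If one
does, then
\[
|g(U\oplus V)-g(U)-g(V)|\le2U\le2\big(W^*(I_i)+W^*(I_j)\big),
\]
and the mean of this bound on that event is $O(a^*\nu)$.

We still have to compare $g(U)$ with $\sum_ig(W(I_i)/B)$. Both vanish if every
$W(I_i)\le\delta$. If $W(I_i)>\delta$, they differ by at most
$2\sum_{j\ne i}W(I_j)/B$. Since $\PP(W(I_i)>\delta)\le\nu/\delta$, this proves
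\eqref{e:add}.

The singletons in \eqref{e:add} give the first term of \eqref{e:step}. For
$r\ge2$, the gap between sets in $I_i$ and $I_{i+r}$ lies between $(r-1)N$ and
$(r+1)N$. So \eqref{e:K} gives
\[
V_{\{i,i+r\}}=\frac{W(I_i)W(I_{i+r})}{Br}\,\big(1+O(1/r+\eps_N)\big),
\]
with a deterministic bound on the error and $\eps_N\to0$. For $r=1$,
\eqref{e:gap} gives $V_{\{i,i+1\}}\le CW^*(I_i)W^*(I_{i+1})/B$. There are $B-r$
pairs at distance $r$, and $\frac{B-r}{Br}=\frac1r-\frac1B$. Hence the pairs
give the second term of \eqref{e:step}, up to $C(1+\eps_N\log B)(a^*)^2$.
\end{proof}

The next result derives \eqref{e:DR}. The word \emph{solution} is defined at
the start of Appendix~\ref{A:DR}.

\begin{proposition}[Subsequential limits]\label{P:limit}
Fix $0\le t_-<t_+$. Let $T\to\infty$ along a sequence, with $N_0$ allowed to
depend on $T$, and set $k(t):=\lfloor tT/\log b\rfloor$. Assume that
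$N_{k(t_-)}\to\infty$, and that $a_k^*=O(1/T)$ uniformly in
$k(t_-)\le k\le k(t_+)$. Define measures on $[0,\infty)$ by
\[
\la\mu_k^T,f\ra:=T\,\E\big[Y_k\,f(T^{-1}\log_+Y_k)\big].
\]
Then, along a subsequence, $\mu^T_{k(t)}\to\mu_t$ weakly for every
$t\in[t_-,t_+]$. The limit is a solution, and its first moments are at most
$M_0$.
\end{proposition}

\begin{proof}
The masses $Ta_k$ are bounded and the first moments are at most $M_0$, so the
measures are tight. By \eqref{e:a}, the mass increases by $O(1/T)$ per step.
Helly's theorem gives a subsequence along which $Ta_{k(t)}\to m(t)$ for all
$t$, with $m(t)-Ct$ non-increasing.

Let $\psi$ be a test function as in \eqref{e:weak}. Apply Lemma~\ref{L:step}
with $\varphi(x)=\psi(x_+/T)$ and $B=b^j$. In the first term of \eqref{e:step}
we use Taylor's formula when $X>\log B$, and the Lipschitz bound otherwise. In
the second term we replace $\varphi(X+X'-\log(Br))$ by $\psi((X_++X'_+)/T)$.
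This costs $O_j(1/T)$ when $X,X'\ge0$, and $O(1)$ otherwise. Since
$\sum_{r<B}1/r=j\log b+O(1)$, we get
\begin{equation}\label{e:disc}
\begin{split}
\la\mu^T_{k+j}-\mu_k^T,\psi\ra
={}&\frac{j\log b}T\Big(\la\mu_k^T*\mu_k^T,\psi\ra-\la\mu_k^T,\psi'\ra\Big)\\
&+O(1/T)+O_j\big(T^{-2}+\E\min(Y_k^*,B)\big),
\end{split}
\end{equation}
where the constant in $O(1/T)$ does not depend on $j$.

For $j=1$ the right side is $O(1/T)$. So $t\mapsto\la\mu^T_{k(t)},\psi\ra$ is
asymptotically Lipschitz. Taking $\psi(x)=1-e^{-\lambda x}$ with rational
$\lambda>0$, we find a further subsequence along which the measures converge
for every $t$.

Now sum \eqref{e:disc} over $k(s)\le k\le k(t)-j$ and divide by $j$. By
\eqref{e:occ} the total error is $O(1/j)+o(1)$. Letting $T\to\infty$ and then
$j\to\infty$ gives \eqref{e:weak}.

It remains to check \eqref{e:mass}. Apply \eqref{e:occ} with $v=e^{\eta T}$.
Fatou's lemma gives $\int\mu_t([0,\eta))\,\dd t\le C\eta$, so $\mu_t(\{0\})=0$
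for a.e.\ $t$. For such $t$, \eqref{e:mass} follows from \eqref{e:weak} by
taking $\psi(x)=1-e^{-\lambda x}$ and letting $\lambda\to\infty$. It extends to
every $t$ by approximation from the left, since $m(t)-Ct$ is non-increasing.
\end{proof}

\subsection{Proof of Theorem~\ref{T:fixed}}

We verify the hypotheses of the uniqueness result, Theorem~\ref{T:unique}, and
then conclude. There are four steps.

\step{Step 1. The system stays dilute.}
We show that, for a suitable $N_0$,
\begin{equation}\label{e:upper}
a_k^*\le C/k\quad\text{for all }k\ge1,\qquad\text{and}\qquad
\lim_{M\to\infty}a^*(M)=0 .
\end{equation}
Let $C_1\ge1$ be the constant of Lemma~\ref{L:decay} for $M=M_0$, and set
$t_0:=64C_1^2$. Say that $N$ is \emph{$T$-small} if $a(N)\le1/T$ and
$a^*(N)\le2b/T$. We claim that there is $T_0$ with the following property. If
$T\ge T_0$, if $N_0\ge T_0$ is $T$-small, and if
$n:=\lceil t_0T/\log b\rceil$, then
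\begin{equation}\label{e:halve}
a_k^*\le4bC_1/T\ \text{ for all }k\le n,\qquad\text{and $N_n$ is $2T$-small.}
\end{equation}

Suppose that this fails along a sequence with $T,N_0\to\infty$. Let $n'$ be the
first $k\le n$ with $a_k>2C_1/T$, or $n'=n$ if there is none. By \eqref{e:a*},
$a_k^*\le4bC_1/T$ for $k\le n'$. By \eqref{e:a}, $n'\ge cT$. So we may assume
that $n'\log b/T\to t_1\in(0,t_0]$.

Apply Proposition~\ref{P:limit} on $[0,t_1]$, with $n'\log b/t_1\sim T$ in
place of $T$. The limit has mass $m(0)\le1$, so $m(t)\le C_1/\sqrt{1+t}$ by
Lemma~\ref{L:decay}. In particular $Ta_{n'}\to m(t_1)\le C_1$. Hence $n'=n$
eventually, and $t_1=t_0$.

Next, $m(t)\le\frac18$ for $t\ge t_0-1$. If $t<t_0$ is close enough to $t_0$,
then \eqref{e:a} gives $a_k\le1/(4T)$ for $k(t)\le k\le n$. Iterating
\eqref{e:a*} over these steps gives $a_n^*\le(b/2+o(1))/T$. So \eqref{e:halve}
holds along the subsequence. This contradiction proves the claim.

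By Theorem~\ref{T:apriori}(iv) there is a $T_0$-small $N_0\ge T_0$. \emph{We
fix this $N_0$ for the rest of the paper.} Applying \eqref{e:halve} with
$T=T_0,2T_0,4T_0,\dots$ gives $a_k^*\le C/k$.

Since $Ma(M)$ is non-decreasing, it follows that $a(M)\to0$. By
Theorem~\ref{T:apriori}(iv) and induction using \eqref{e:a*}, we have
$a^*(M)\le\eps_0$ for all large $M$. Then \eqref{e:a*} gives
$\limsup a^*\le\frac12\limsup a^*$. This proves \eqref{e:upper}.

\step{Step 2. Exponential moments.}
We show that for some $\sigma\in(0,\alpha/2]$ and all large $k$,
\begin{equation}\label{e:exp}
\E(Y_k^*)^{1+\sigma/k}\le C/k .
\end{equation}
Let $p\ge2$ be a large number, chosen below. Set
$\ell(x):=\ell_0+\log(1+x)$, where $\ell_0:=\max(\log C_0,2p/\alpha)$. For
products of at least two factors, $\ell(C_0\prod x_i)\le\sum\ell(x_i)$. The
function $x\ell(x)$ is admissible. By \eqref{e:rec*} and
Theorem~\ref{T:apriori}(ii), the numbers $v_k:=\E[Y_k^*\ell(Y_k^*)]$ satisfy
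$v_{k+1}\le C_p+(\frac14+Ca_k^*)v_k$. Hence $\sup_kv_k\le C_p$.

Let $\Psi(y):=y^pe^y$ and $g_k(x):=x\Psi(\sigma\ell(x)/k)$. This function is
admissible, because $0\le xg_k'/g_k\le1+p/\ell_0+\sigma\le1/\theta$. Put
$H_k:=\E g_k(Y_k)$ and $H_k^*:=\E g_k(Y_k^*)$. Since
$g_{k+1}\le(\frac k{k+1})^pg_k$, Lemma~\ref{L:rec} gives
\begin{equation}\label{e:H}
H_{k+1}\le\Big(\frac k{k+1}\Big)^pH_k+R_{N_k}(g_k),\qquad
H^*_{k+1}\le bH_k+\tfrac14H_k^*+R_{N_k}(g_k).
\end{equation}

To bound the remainder we use that, for $y_1\ge\cdots\ge y_m>0$ and
$2\le m\le b$,
\begin{equation}\label{e:Psi}
\Psi\Big(\sum_iy_i\Big)\le e^2\Psi(y_1)
+C_p\big(y_1+\Psi(y_1)\big)\big(y_2+\Psi(y_2)\big)\prod_{i\ge3}\big(1+\Psi(y_i)\big).
\end{equation}
Indeed, if $y_2\le\min(y_1,1)/(pb)$, the first term suffices. Otherwise
$(\sum y_i)^p\le b^py_1^p\le C_p\,y_2(y_1+y_1^p)$, and we conclude with
$ye^y\le ey+\Psi(y)$ and $e^y\le e+\Psi(y)$.

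Suppose that
\begin{equation}\label{e:ind}
H_k\le\sigma/k,\qquad H_k^*\le4b\sigma/k .
\end{equation}
Apply \eqref{e:Psi} to the numbers $\sigma\ell(W^*(I_i))/k$, summing over their
possible orderings. By independence and \eqref{e:upper},
\[
R_{N_k}(g_k)\le Ca_k^*H_k^*+C_p(\sigma v_k/k+H_k^*)^2
\le(C_2+C_p'\sigma)\,\sigma/k^2,
\]
where $C_2$ does not depend on $p$ or $\sigma$.

Take $p:=C_2+3$. Choose $k_0$ so large that, for $k\ge k_0$,
\[
\Big(\frac k{k+1}\Big)^p\frac1k+\frac{C_2+1}{k^2}\le\frac1{k+1},\qquad
\frac{2b}k+\frac{C_2+1}{k^2}\le\frac{4b}{k+1}.
\]
Finally choose $\sigma$ so small that $C_p'\sigma\le1$ and \eqref{e:ind} holds
at $k_0$. This is possible since $H_{k_0}\le H^*_{k_0}=O(\sigma^p)$. By
\eqref{e:H}, the bounds \eqref{e:ind} then hold for all $k\ge k_0$. They imply
\eqref{e:exp}, because $e^y\le e+\Psi(y)$.

\step{Step 3. Lower bound.}
By Lemma~\ref{L:crit} and Theorem~\ref{T:apriori}(i), we have
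$\E(Y_k^*)^{1+s}>c_0s$ for all $s\in(0,\alpha)$. Take $s=\sigma/(2k)$. The
Cauchy--Schwarz inequality and \eqref{e:exp} give $a_k^*\ge c/k$. On the other
hand, \eqref{e:a}, \eqref{e:a*} and \eqref{e:upper} give
\[
a^*_{k+j}\le2b\,(a_k+Cj/k^2)+C2^{-j}/k .
\]
Fixing $j$ large, we conclude that $a_k\ge c/k$ for all large $k$.

\step{Step 4. Conclusion.}
Let $T\to\infty$ along any sequence. Apply Proposition~\ref{P:limit} on the
intervals $[1/n,n]$ and take a diagonal subsequence. We obtain a solution on
$(0,\infty)$, which satisfies the hypotheses of Theorem~\ref{T:unique} by
Steps 1--3. So it is \eqref{e:sol}. Taking $T=k\log b\sim\log N_k$ and $t=1$,
we find that $\mu_k^T\to2e^{-2x}\dd x$. This limit has no atom at $0$, so we
may replace $\log_+$ by $\log$. This proves \eqref{e:fixed} along $(N_k)$.

For general $N$, fix $j$ and choose $k$ such that
$B:=\lfloor N/N_k\rfloor\in[b^j,b^{j+1})$. Then $T:=k\log b\sim\log N$, and
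\[
\tfrac B{B+1}\,W_{BN_k}\le W_N\le\tfrac{B+1}B\,W_{(B+1)N_k}.
\]
For $\lambda>0$ let $g(x):=x(1-e^{-\lambda\log_+(x)/T})$. This function is
non-decreasing, and $g(vx)=vg(x)+O(x/T)$ for $v\in[\frac12,2]$. By
Lemma~\ref{L:step}, both $\E g(W_{BN_k})$ and $\E g(W_{(B+1)N_k})$ equal
$\E g(Y_k)+O_j(T^{-2})$. Letting $N\to\infty$ and then $j\to\infty$, we get
$T\,\E g(W_N)\to\lambda/(2+\lambda)$.

In the same way, \eqref{e:a} gives $\limsup Ta(N)\le1$. Letting
$\lambda\to\infty$ gives $\liminf Ta(N)\ge1$. So the masses and the Laplace
transforms converge, and \eqref{e:fixed} follows. \qed

\section{Key properties of the critical polymer}\label{S:paths}

In this section we prove Theorems~\ref{T:finite} and~\ref{T:last}. When
$h=h_c>0$ we keep the notation of Section~\ref{S:conv}. Lemma~\ref{L:occ} and
\eqref{e:upper}, together with \eqref{e:occ} on dyadic ranges of $l$, give for
large $k$
\begin{equation}\label{e:tails}
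\sum_{l\ge k}\E\chi(Y_l^*/y)\le\frac C{ky}\quad\forall y>0,\qquad
\sum_{l\ge k}\frac1l\,\E\min(Y_l^*,l)\le\frac{C\log k}{k^2}.
\end{equation}
We also need a weighted version of $S_N$, namely
\[
S_N^*:=\sum_{n=0}^NZ_n\Big(\frac{N+1}{N+1-n}\Big)^{1/(2\theta)}\ge S_N .
\]

\step{Proof of Theorem~\ref{T:finite}(i).}
Split each trajectory at its last point in $[0,N_k]$, and bound the next jump
as in \eqref{e:gap}. This gives
\begin{equation}\label{e:S}
S_{N_{k+1}}\le S_{N_k}+\xi_kS^*_{N_k},\qquad
S^*_{N_{k+1}}\le C_3S_{N_k}+\xi_kS^*_{N_k},
\end{equation}
where $\xi_k:=C\,W^*((N_k,N_{k+1}])^{1/\theta}$ and $C_3:=2^{1/(2\theta)}$. By
\eqref{e:dec},
\begin{equation}\label{e:xi}
\E\xi_k^\theta\le C/k,\qquad\E\min(\xi_k,1)\le C\,\E\chi(Y_k^*)+C/k^2 .
\end{equation}
So $\sum_k\xi_k<\infty$ a.s., by \eqref{e:tails}. At step $k$, the quantity
$\max(S_{N_k},S^*_{N_k}/C_3)$ is multiplied by at most $1+C_3\xi_k$. Hence
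$S_\infty<\infty$ and $\sup_kS^*_{N_k}<\infty$ a.s.

Consider next $\p_N^{\omega,\rm c}$, whose total weight is $Z_N/z_N$. Choose
$k$ with $3N_k\le N<3N_{k+1}$, and let $I:=(N_k,N-N_k)$. We write $\bar Z$ and
$\bar S^*$ for quantities built from $\bar\omega$. By \eqref{e:gap}, the
trajectories that meet $I$ have weight at most
\[
C\,K(N)\,S^*_{N_k}\,\bar S^*_{N_k}\,W^*(I)^{1/\theta}.
\]
By \eqref{e:upper}, this is $o(K(N))$ in probability. The other trajectories
have weight
\[
\sum_{n,n'\le N_k}Z_n\,K(N-n-n')\,\bar Z_{n'}\ \ge\ K(N).
\]
The ratio $K(N-n-n')/K(N)$ is uniformly bounded in this sum, and it tends to
$1$ for fixed $n,n'$. The sequences $(Z_n)$ and $(\bar Z_n)$ have the same law
and are a.s.\ summable. The statement on $\p_N^{\omega,\rm c}$ follows. We also
see that $Z_N/(z_NK(N))$ is tight.

Under $\p_N^\omega$, the trajectories with last point $n$ have weight
$Z_n\overline K(N-n)$. For $n\le N/2$ the ratio
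$\overline K(N-n)/\overline K(N)$ is bounded, and it tends to $1$ for fixed
$n$. So it is enough to show that the range $n>N/2$ is negligible. By
\eqref{e:K},
\[
\sum_{N/2<n\le N}Z_n\frac{\overline K(N-n)}{\overline K(N)}
\le C\sum_{N/2<n\le N}\frac{N+1-n}{N+1}\cdot\frac{Z_nK(N+1-n)}{K(N+1)} .
\]
Up to a tight factor, the last fraction is the probability under
$\p_{N+1}^{\omega,\rm c}$ that $n$ is the last contact before $N+1$. We have
just shown that the distance from this contact to $\{0,N+1\}$ is tight. So the
right side tends to $0$ in probability. \qed

\step{Proof of Theorem~\ref{T:finite}(ii).}
Here $h=h_c=0$, so $\alpha<\frac12$ by \eqref{e:shift}. For any $m\ge1$,
splitting at the first point in $[m,\infty)$ shows that $S_\infty<\infty$ if
and only if $\sum_{m\le i\le n}K(i)z_iZ(i,n)<\infty$. Thus
$\{S_\infty<\infty\}$ is a tail event. Suppose that it has probability one.
Since $S_{2N}\ge S_N(1+cW((N,2N])^{1/\theta})$, we then have $W_N\to0$ in
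probability. Moreover
\[
\E W_N^{1+\alpha}\le CN^{-\alpha}\sum_{n\le N}\p(n\in\tau)
\le CN^{-\alpha}/\overline K(N)\le C .
\]
Therefore $\E W_N^{1+s}\to0$ for $s:=\alpha/2$.

Because $1/(2\theta)<1$, the average of $W^*((m,n])^{1/\theta}$ over $0\le m<N$
and $2N<n\le3N$ is at most $CW_{3N}^{1/\theta}$. By concavity of
$x^{\theta(1+s)}$, there is a length $M$ with $\E(W_M^*)^{1+s}<c_0s$. This
inequality persists for some $h>0$. Lemma~\ref{L:crit} then gives $F(h)=0$,
which contradicts $h_c=0$. So $S_\infty=\infty$ a.s.

The normalizing constant of $\p_N^\omega$ is at least $\overline K(N)S_N$. The
weight of the trajectories with at most $m$ points has mean
$\p(\tau_m>N)\le C_m\overline K(N)$. Their ratio tends to $0$ in probability.
\qed

\step{Proof of Theorem~\ref{T:last}.}
Put $t_k:=\log N_k$ and
$P_k:=\E\,\p_\infty^\omega(\max\tau>N_k)=\E[1-S_{N_k}/S_\infty]$. By
monotonicity in $n$, it suffices to show that $P_k\sim2\kappa/t_k$. Fix $j\ge1$
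and $B:=b^j$, and define
\[
\Phi_k:=\frac1j\sum_{l\ge k}\int_1^B\E\chi(Y_l/u)\,\dd u .
\]
By \eqref{e:tails}, $\Phi_k\le C/k$. We prove that, as $k\to\infty$,
\begin{gather}
P_k\ge\Phi_k-\frac{C/j+o(1)}k,\qquad
P_{k+j}\le\Phi_k+\frac{C/j+o(1)}k,\label{e:P}\\
|t_k\Phi_k-2\kappa|\le C/j+o(1),\label{e:flux}
\end{gather}
with $C$ independent of $j$. The theorem follows by letting $j\to\infty$.

\smallskip
We start with \eqref{e:P}. Let $\zeta_l:=(S_{BN_l}/S_{N_l}-1)^\theta$, so that
\begin{equation}\label{e:prod}
S_{N_l}/S_\infty=\prod_{i\ge0}\big(1-\chi(\zeta_{l+ij})\big).
\end{equation}
Cut $(0,BN_l]$ into blocks $I_1,\dots,I_B$ of length $N_l$. For $r\ge3$, a jump
from $[0,N_l]$ into $I_r$ has length between $(r-2)N_l$ and $rN_l$. Set
$\varrho_l:=(S^*_{N_l}/S_{N_l})^\theta$. Using \eqref{e:K}, \eqref{e:gap} and
\eqref{e:dec}, we find deterministic $\eta_l\to0$ such that
\begin{align}
\zeta_l&\ge\zeta_l^-:=(1-\eta_l)\bigoplus_{r=3}^B\frac{W(I_r)}r,\notag\\
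\zeta_l&\le\bigg((1+\eta_l)\bigoplus_{r=3}^B\frac{W(I_r)}{r-2}\bigg)
\oplus C\varrho_lW^*(I_2)\oplus
\bigoplus_{\substack{J\subseteq\{2,\dots,B\}\\|J|\ge2}}
C_B\,\varrho_l\prod_{i\in J}W^*(I_i).\label{e:zeta}
\end{align}

By \eqref{e:S}, $\varrho_l\le C+e_l$, where
$e_l:=\xi_{l-1}^\theta\varrho_{l-1}$ is a product of independent factors. With
\eqref{e:xi}, this shows that $\E\varrho_l$ is bounded and $\E e_l\le C/l$.
Both $\varrho_l$ and $e_l$ depend only on the environment in $I_1$.

The term $e_lW^*(I_2)$ and each term with $|J|\ge2$ in \eqref{e:zeta} have the
form $\Xi\,W^*(I_i)$, with $\Xi$ independent of $W^*(I_i)$ and
$\E\Xi\le C_B/l$. By Jensen's inequality in $\Xi$,
\[
\E\chi(\Xi\,W^*(I_i))\le\E\min(1,\Xi\,W^*(I_i))\le\frac{C_B}l\,\E\min(Y_l^*,l).
\]
Since $\chi$ is admissible, we obtain
\[
\E\chi(\zeta_l)\le(1+o(1))\int_1^B\E\chi(Y_l/u)\,\dd u
+C\,\E\chi(Y_l^*)+\frac{C_B}l\,\E\min(Y_l^*,l).
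\]
In the other direction we use
$\chi(x\oplus y)\ge\chi(x)+\chi(y)-2\chi(x)\chi(y)$. By independence,
\[
\E\chi(\zeta_l^-)\ge(1-o(1))\sum_{r=3}^B\E\chi(Y_l/r)
\ge(1-o(1))\int_1^B\E\chi(Y_l/u)\,\dd u-2\,\E\chi(Y_l^*).
\]
The variables $(\zeta^-_{l+ij})_{i\ge0}$ are independent, and
$\sum_i\E\chi(\zeta^-_{l+ij})\to0$ as $l\to\infty$. So \eqref{e:prod} gives
\[
(1-o(1))\sum_{i\ge0}\E\chi(\zeta^-_{l+ij})\le P_l\le\sum_{i\ge0}\E\chi(\zeta_{l+ij}).
\]
Now average over $k\le l<k+j$. Using $P_{k+j}\le P_l\le P_k$ and
\eqref{e:tails}, we get \eqref{e:P}.

\smallskip
We finally prove \eqref{e:flux}. For $\delta\in(0,1)$ let
$\chi_\delta:=(\chi-\chi(\delta))_+$. Then
$0\le\chi-\chi_\delta\le2\delta^{1/\theta}\chi(\cdot/\delta)$. By
\eqref{e:tails}, replacing $\chi$ by $\chi_\delta$ changes $\Phi_k$ by at most
$C\delta^\alpha/k$. Define
\[
g(x):=\int_1^\infty\chi_\delta(x/u)\,\dd u=x\varphi(\log x),
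\qquad\text{where}\quad\varphi(\log x)=\int_0^x\chi_\delta(v)\,\frac{\dd v}{v^2}.
\]
The function $\varphi$ is $1$-Lipschitz and vanishes on
$(-\infty,\log\delta]$. It increases to a limit $\kappa_\delta\le\kappa$, and
$\kappa_\delta\to\kappa$ as $\delta\to0$. Since
$g(x)-Bg(x/B)=\int_1^B\chi_\delta(x/u)\,\dd u$, Lemma~\ref{L:step} with $N=N_l$
reads
\[
\int_1^B\E\chi_\delta(Y_l/u)\,\dd u=\E g(Y_l)-\E g(Y_{l+j})
+\sum_{r<B}\frac1r\,\E\big[WW'\varphi(X+X'-\log(Br))\big]+\Delta_l .
\]
By Theorem~\ref{T:fixed}, $\E g(Y_l)\sim\kappa_\delta/t_l$, and each
expectation in the sum over $r$ is asymptotic to $\kappa_\delta/t_l^2$.

Sum over $l\ge k$ and divide by $j$. The telescoping part gives
$(\kappa_\delta+o(1))/t_k$. Since $\sum_{l\ge k}t_l^{-2}\sim1/(t_k\log b)$, the
sum over $r$ gives $(\kappa_\delta+O(1/j)+o(1))/t_k$. By \eqref{e:upper} and
\eqref{e:tails}, the errors $\Delta_l$ give $(O(1/j)+o(1))/k$. Letting
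$k\to\infty$ and then $\delta\to0$ proves \eqref{e:flux}. \qed

\appendix

\section{The Derrida--Retaux equation}\label{A:DR}

Let $(\mu_t)$ be a measurable family of finite measures on $[0,\infty)$,
indexed by a time interval. Assume that the masses $m(t)$ are locally bounded
and that the first moments are bounded by a constant $M$. We call $(\mu_t)$ a
\emph{solution} if, for all $s<t$,
\begin{gather}
\la\mu_t-\mu_s,\psi\ra
=\int_s^t\big(\la\mu_r*\mu_r,\psi\ra-\la\mu_r,\psi'\ra\big)\,\dd r,\label{e:weak}\\
m(t)\le m(s)+\int_s^tm(r)^2\,\dd r .\label{e:mass}
\end{gather}
Here $\psi$ is any $C^2$ function such that $\psi(0)=0$ and $\psi,\psi',\psi''$
are bounded.

For $u\in\R$ let $d_t(u):=1-2\la\mu_t,\sin(ux)/u\ra$, with
$d_t(0):=1-2\la\mu_t,x\ra$. Taking $\psi(x)=\sin(ux)/u$ in \eqref{e:weak} gives
$\partial_td_t(u)=2\la\mu_t,\cos ux\ra\,d_t(u)$. Hence
\begin{equation}\label{e:d}
d_t(u)=d_s(u)\exp\Big(2\int_s^t\la\mu_r,\cos ux\ra\,\dd r\Big),
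\qquad|d_t(u)|\le1+2M .
\end{equation}
The case $u=0$ follows by continuity. Both results below rest on this identity.

\begin{lemma}[Decay of the mass]\label{L:decay}
There is $C_1=C_1(M)$ such that every solution on an interval $[0,t_+]$ with
$m(0)\le1$ satisfies $m(t)\le C_1/\sqrt{1+t}$.
\end{lemma}

\begin{proof}
Constants in this proof depend only on $M$. Fix $s<t$ and let
$\Sigma:=\int_s^tm(r)\,\dd r$. We first show that
\begin{equation}\label{e:clock}
e^\Sigma\le C\big(1+(t-s)m(s)\big).
\end{equation}
Since $\la\mu_r,\cos ux\ra\ge m(r)-M|u|$, \eqref{e:d} gives
$|d_s(u)|\le Ce^{-2\Sigma}$ for $|u|\le1/(t-s)$. We may assume that this bound
is at most $\frac12$, since otherwise \eqref{e:clock} is clear. Then $\mu_s$
has first moment at least $\frac14$. At least $\frac18$ of this comes from
$x\ge1/(8m(s))$. For $u=1/(t-s)$ we deduce that
\[
2Ce^{-2\Sigma}\ge d_s(u)-d_s(0)=2\Big\la\mu_s,\,x\Big(1-\frac{\sin ux}{ux}\Big)\Big\ra
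\ge c\min\Big(1,\frac u{m(s)}\Big)^2,
\]
which is \eqref{e:clock}.

By \eqref{e:mass} and Gronwall's lemma, $m(t)\le m(r)\exp\int_r^tm$ for
$r\le t$. Integrating over $r\in[s,t]$ gives $(t-s)m(t)\le e^\Sigma$. Therefore
\[
m(t)\le e^\Sigma\min\Big(m(s),\frac1{t-s}\Big)\le C\,m(s)\qquad\text{for all }s<t .
\]
In particular $m(t)\le C$. Also $t\,m(t)\le C\int_0^tm\le C\log(2+t)$, by
\eqref{e:clock} with $s=0$.
\end{proof}

Equation \eqref{e:DR} has other self-similar solutions, with heavy tails
\cite{CDDS}. So uniqueness requires a moment condition.

\begin{theorem}[Uniqueness]\label{T:unique}
Let $(\mu_t)$ be a solution on $(0,\infty)$. Assume that $c/t\le m(t)\le C/t$
and $\la\mu_t,x^5\ra\le Ct^4$ for all $t>0$. Then
$\mu_t(\dd x)=2t^{-2}e^{-2x/t}\,\dd x$ for all $t>0$.
\end{theorem}

\begin{proof}
Since $\int^\infty m=\infty$, \eqref{e:d} forces $d_t(0)=0$, that is,
$\la\mu_t,x\ra=\frac12$. It follows that
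\[
d_t(u)=q(t)u^2+O(t^4u^4),\qquad\text{where }q(t):=\tfrac13\la\mu_t,x^3\ra .
\]
H\"older's inequality gives $q(t)\ge ct^2$. Dividing \eqref{e:d} by $u^2$ and
letting $u\to0$, we get $q(t)=q(s)\exp(2\int_s^tm)$.

For $\operatorname{Re}\lambda\ge0$ define
\[
G_t(\lambda):=\exp\int_0^t\la\mu_r,1-e^{-\lambda x}\ra\,\dd r .
\]
This function is continuous on the closed half-plane and holomorphic inside it.
The integrand has non-negative real part and modulus at most
$\min(|\lambda|/2,2C/r)$. Hence
\begin{equation}\label{e:G}
1\le|G_t(\lambda)|\le(2+|\lambda|t)^{C}.
\end{equation}
Divide \eqref{e:d} by $q(t)$ and let $s\to0$. Since $d_s(u)/q(s)\to u^2$, we
obtain
\begin{equation}\label{e:WH}
d_t(u)\,G_t(iu)\,G_t(-iu)=q(t)\,u^2 .
\end{equation}

Let $\lambda=iu$. The logarithmic derivative in $t$ of
$e^{\lambda t}G_t(-\lambda)/G_t(\lambda)$ is $\lambda\,d_t(u)$. By
\eqref{e:WH}, its derivative is therefore
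$-\lambda^3q(t)e^{\lambda t}G_t(\lambda)^{-2}$. Integrating from $0$, we find
\[
G_t(-\lambda)=G_t(\lambda)\Big(e^{-\lambda t}
-\lambda^3\int_0^tq(r)\,e^{-\lambda(t-r)}\,G_r(\lambda)^{-2}\,\dd r\Big).
\]
The right side is continuous for $\operatorname{Re}\lambda\ge0$ and holomorphic
for $\operatorname{Re}\lambda>0$. By \eqref{e:G} it grows at most polynomially.
We use it to define $G_t$ on the left half-plane. By Morera's theorem $G_t$ is
then entire, and by Liouville's theorem it is a polynomial.

As $u\to\infty$ we have $d_t(u)\to1$, so \eqref{e:WH} shows that $G_t$ has
degree one. Since $G_t(0)=1$ and $G_t'(0)=t/2$, we conclude that
$G_t(\lambda)=1+\lambda t/2$. For $\lambda>0$, the integrand defining $G_t$ is
continuous in $r$ by \eqref{e:weak}. Differentiating in $t$ gives
\[
\la\mu_t,1-e^{-\lambda x}\ra=\frac\lambda{2+\lambda t}.
\]
This identifies $\mu_t$ on $(0,\infty)$. In particular $q(t)=t^2/4$, so
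$m(t)=1/t$ for a.e.\ $t$. By \eqref{e:mass}, $m(t)\le1/t$ for every $t$. So
there is no atom at $0$.
\end{proof}

\end{document}
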